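\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
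\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fC}{\mathfrak C}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\hox}{\mathbin{\hat\otimes}}
\newcommand{\Aloc}{\cA_{\rm loc}}

\begin{document}
\title{Completeness of the index for symmetry protected topological phases of one-dimensional fermion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\Z_2\times H^1(G,\Z_2)\times H^2(G,U(1)_\pp)$-valued index of Bourne and Ogata is a complete invariant for infinite fermionic chains with a faithful on-site unitary/anti-unitary action of a finite group $G$. Two finite range interactions with unique gapped ground states have the same index if and only if they are joined by a smooth, uniformly gapped path of symmetric finite range interactions. No ancillas are added, and neither translation invariance nor a matrix product form is assumed. We also show that the index is constant along merely continuous gapped paths, and that it takes every value when $G$ does not contain the fermion parity. The same proof classifies quantum spin chains.
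\end{abstract}
\maketitle

\section{Introduction}

A symmetry protected topological (SPT) phase \cite{GW} is a path component of the set of Hamiltonians with a given symmetry and a unique gapped ground state. A classification of these phases has two halves. One needs an index that is constant on components, and one needs a path between any two Hamiltonians with the same index. For matrix product states (MPS) both halves are understood, for spin chains \cite{CGW,SPC} and for fermions \cite{FK,BWHV,KTY}. A general gapped ground state, however, is only approximately an MPS.

The first half was settled for general interactions by Ogata \cite{O1} for spin chains and by Bourne and Ogata \cite{BO} for fermionic chains. The main theorem of \cite{BO} says that their index is constant along smooth gapped paths whose ground states obey a differentiability condition. It leaves open whether the index separates the phases.

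Earlier results on the second half concern states rather than paths of finite range interactions. Ogata \cite{O2} classified symmetric split states of spin chains up to automorphisms on which no uniform locality is imposed. Mazhar and Shapiro \cite{MS} recently proved a result of this kind for the $\Z_2$-index of fermionic chains. Kapustin, Sopenko and Yang \cite{KSY} showed that the $H^2(G,U(1))$-index classifies invertible states of spin chains with a finite unitary symmetry, up to ancillas and quasi-local evolutions; see \cite{CDJ} for continuous groups. De Roeck, Fraas and Carvalho \cite{DFC} then proved that every gapped ground state of a finite range spin chain is a quasi-local evolution of a product state. Taken together, \cite{KSY} and \cite{DFC} give a stable classification of gapped states of spin chains with unitary symmetry, with interpolating Hamiltonians of infinite range.

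In this paper we solve the classification problem in the form posed in \cite{BO}. We treat fermions and anti-unitary symmetries, keep the algebra fixed, and construct paths of strictly finite range with a unique ground state at every point. To our knowledge the last two features are new for spin chains as well. The external inputs are the split property, the area law and the Lieb--Robinson bound. We do not use the results of \cite{KSY,DFC}.

\subsection{Setting and outline}

Fix $d\geq1$. Let $\cA$ be the CAR-algebra over $l^2(\Z)\otimes\C^d$, with subalgebras $\cA_X$ for $X\subset\Z$, local algebra $\Aloc$ and parity automorphism $\Theta$. Let $G$ be a finite group and $\pp:G\to\Z_2$ a homomorphism. A \emph{representation} of $G$ is a homomorphism $g\mapsto U_g$ such that $U_g$ is unitary if $\pp(g)=0$ and anti-unitary if $\pp(g)=1$. We fix a representation $U$ on $\C^d$. Acting at every site, it induces linear/anti-linear automorphisms $\alpha_g$ of $\cA$.

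We consider interactions $\Phi$ of finite range with $\sup_X\|\Phi(X)\|<\infty$, whose terms $\Phi(X)\in\cA_X$ are self-adjoint, even and $\alpha$-invariant. Let $\cG$ be the set of those $\Phi$ which have exactly one ground state $\omega$, and whose GNS Hamiltonian has no spectrum in $(0,\gamma)$ for some $\gamma>0$. We call such a $\gamma$ a gap. This is the set $\cG_f^{e,\alpha}$ of \cite{BO}. The index $\ind\Phi$ is recalled in Section \ref{sec:index}.

\begin{defn}\label{def:path}
A \emph{gapped path} is a family $\Phi(s)\in\cG$, $s\in[0,1]$, with common bounds on the range and on $\|\Phi(X;s)\|$ and with a common gap, such that each $s\mapsto\Phi(X;s)$ is continuous. It is \emph{smooth} if in addition the following hold.
\begin{enumerate}
\item[(a)] The maps $s\mapsto\Phi(X;s)$ are $C^\infty$, and each derivative is bounded uniformly in $X$ and $s$.
\item[(b)] There is a $C$ such that, for every finite interval $X$ and $A\in\cA_X$, the ground state expectation $\omega_s(A)$ is $C^1$ in $s$ and $|\dot\omega_s(A)|\le C|X|\,\|A\|$.
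\end{enumerate}
\end{defn}

The paths admitted in \cite[Assumption 3.2]{BO} are gapped paths. Conversely, smooth gapped paths satisfy that assumption: its condition (vii) follows from (b) by writing an observable as a telescoping sum of local ones. Smooth gapped paths can be concatenated after a reparametrization which is flat at the endpoints.

\begin{thm}\label{thm:main}
Suppose that $U$ is injective. For $\Phi_0,\Phi_1\in\cG$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\ind\Phi_0=\ind\Phi_1$.
\item[(ii)] $\Phi_0$ and $\Phi_1$ are joined by a smooth gapped path.
\item[(iii)] $\Phi_0$ and $\Phi_1$ are joined by a gapped path.
\end{enumerate}
If moreover $-1\notin U(G)$, the index is a bijection from the set of phases onto
\[
\Z_2\times H^1(G,\Z_2)\times H^2(G,U(1)_\pp).
\]
\end{thm}

For example, for every $d\ge1$ there are exactly two phases without symmetry, and exactly eight when $G=\Z_2$ acts by complex conjugation. Injectivity is a normalization, because $\cG$ depends only on the group $U(G)$. A projective $U$ which generates a finite group is covered by replacing $G$ with that group. Our paths generally have a larger range than their endpoints, and they are not translation invariant.

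Section \ref{sec:index} collects what we need about the index. In Section \ref{sec:vb} we approximate a gapped ground state, uniformly along the chain, by the ground state of a commuting projection interaction $N$ of valence bond type. Section \ref{sec:stab} deduces (iii)$\Rightarrow$(i). Section \ref{sec:line} is the analytic core: it shows that the straight line from $\Phi$ to $N$ is a smooth gapped path. In Section \ref{sec:complete} we connect valence bond interactions with equal index and finish the proof. There we also treat non-injective $U$ and spin chains. Appendix \ref{app} contains the locality estimates.

\section{The index of fermionic SPT phases}\label{sec:index}

Until Section \ref{sec:var} we assume that $U$ is injective and identify $G$ with $U(G)$. Put $K=G\cup(-G)$, so that $K=G$ or $K=G\times\{\pm1\}$. This group acts on $\cA$, with $-1$ acting as $\Theta$. The words \emph{invariant} and \emph{equivariant} refer to $K$. In particular, invariant elements are even.

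A representation $u$ of $K$ grades its Hilbert space by $\Gamma=u_{-1}$, which commutes with every $u_k$. For two such spaces we identify $\cB(E)\hox\cB(E')$ with $\cB(E\otimes E')$ by $a\hox b\mapsto a\Gamma^{\partial b}\otimes b$, where $\partial b$ is the degree of $b$. The product action is then implemented by $u\otimes u'$.

\subsection{Graded von Neumann algebras and bonds}

\begin{defn}
A \emph{$K$-algebra} is a type I von Neumann algebra $\cR$ with a linear/anti-linear action of $K$, graded by the action of $-1$, whose even central elements are scalars. A \emph{corner} of $\cR$ is an algebra $e\cR e$ with $e\neq0$ an invariant projection. Isomorphisms of $K$-algebras are required to be equivariant.
\end{defn}

By \cite[Lemma A.2 and the proof of Proposition 2.9]{BO}, a $K$-algebra has one of two forms.
\begin{itemize}
\item[$\kappa=0$:] $\cR=\cB(\cK)$, graded by a self-adjoint unitary $\Gamma$. The group $G$ acts by $\Ad V_g$ for a projective representation $V$, and $V_g\Gamma V_g^*=(-1)^{\qq(g)}\Gamma$.
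\item[$\kappa=1$:] $\cR=\cB(\cK)\otimes\fC$, where $\cB(\cK)$ is even and $\fC$ is generated by an odd self-adjoint unitary $b$. The group $G$ acts on $\cB(\cK)$ by $\Ad V_g$, and $g$ maps $b$ to $(-1)^{\qq(g)}b$.
\end{itemize}
If $\upsilon$ is the cocycle of $V$, the index is $\Ind\cR=(\kappa,\qq,[\upsilon])$, as in \cite[Definition 2.10]{BO}.

The graded tensor product of a finite-dimensional $K$-algebra with any $K$-algebra is a $K$-algebra, since an inner grading can be untwisted and $\fC\hox\fC\cong\mathrm M_2$. A non-zero normal homomorphism from a $K$-algebra which respects the grading is injective. A finite-dimensional $K$-algebra has a unique even tracial state $\tr$.

\begin{lem}\label{lem:link}
A corner of a $K$-algebra is a $K$-algebra with the same index. Conversely, let $\cR,\cR'$ be $K$-algebras of dimension at most $D$ with the same index. Then they are isomorphic to the corners given by two orthogonal projections in one $K$-algebra of dimension at most $4D$.
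\end{lem}
\begin{proof}
An invariant projection lies in $\cB(\cK)$ and commutes with $V$, and with $\Gamma$ if $\kappa=0$. Restricting to its range proves the first claim. For the second, multiply the $V'_g$ by phases so that $V$ and $V'$ have the same cocycle. Let $G$ act on $\cB(\cK\oplus\cK')$ by $\Ad(V\oplus V')$. If $\kappa=1$, tensor with $\fC$ and let $g$ map $b$ to $(-1)^{\qq(g)}b$. If $K\neq G$, let $-1$ act by $\Ad(\Gamma\oplus\Gamma')$ when $\kappa=0$, and by $b\mapsto-b$ when $\kappa=1$. This commutes with the action of $G$ because $\qq=\qq'$.
\end{proof}

The \emph{graded commutant} of a graded algebra $\cM$ of operators is the span of the homogeneous $a$ with $ab=(-1)^{\partial a\partial b}ba$ for all homogeneous $b\in\cM$.

\begin{lem}\label{lem:schmidt}
Let $u$ be a representation of $K$ on $\cH$. Let $\cM^+\subset\cB(\cH)$ be a unital von Neumann subalgebra which is a $K$-algebra under $\Ad u$, and let $\cM^-$ be its graded commutant.
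\begin{enumerate}
\item[(i)] $\cM^-$ is a $K$-algebra with graded commutant $\cM^+$. It is the only graded von Neumann algebra which graded-commutes with $\cM^+$ and generates $\cB(\cH)$ together with it.
\item[(ii)] An invariant unit vector $\Omega$ has invariant reduced density matrices $\rho^\pm\in\cM^\pm$. For $\mu>0$, the projections $e^\pm=1_{[\mu,1]}(\rho^\pm)$ satisfy $e^-\Omega=e^+\Omega$. If this vector is non-zero, it is cyclic and separating for both corners $e^\pm\cM^\pm e^\pm$ acting on $e^-e^+\cH$, and $\dim e^-e^+\cH\le2\mu^{-2}$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\kappa=0$, write $\cH=\cK^-\otimes\cK^+$ with $\Gamma=\Gamma^-\otimes\Gamma^+$ and $\cM^+=1\otimes\cB(\cK^+)$. Then
\begin{equation}\label{eq:nf0}
\cM^-=\cB(\cK^-)^{(0)}\otimes1+\cB(\cK^-)^{(1)}\otimes\Gamma^+ .
\end{equation}
If $\kappa=1$, then $b$ and $\Gamma$ generate a copy of $\mathrm M_2$ which commutes with the even part of $\cM^+$. Hence $\cH=\cK^-\otimes\cK^+\otimes\C^2$ with $\Gamma=\sigma_z$, and
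\begin{equation}\label{eq:nf1}
\cM^+=1\otimes\cB(\cK^+)\otimes\{\sigma_x\}'',\qquad \cM^-=\cB(\cK^-)\otimes1\otimes\{\sigma_y\}''.
\end{equation}
A graded subalgebra of $\cM^-$ has the form $\cN_0\otimes1+\cN_1\otimes\Gamma^+$, respectively $\cN_0\otimes1\otimes1+\cN_1\otimes1\otimes\sigma_y$. Together with $\cM^+$ it generates $\cB(\cH)$ exactly when $\cN_0+\cN_1=\cB(\cK^-)$, respectively $\cN_0=\cN_1=\cB(\cK^-)$. This gives (i).

As $\Omega$ is even, it is a vector of $\cK^-\otimes\cK^+$, tensored with the even vector of $\C^2$ if $\kappa=1$. Its reduced density matrices on $\cK^\pm$ are even. They lie in $\cM^\pm$ and are determined by the vector state, so they are invariant. The rest is the Schmidt decomposition.
\end{proof}

\begin{defn}
A \emph{bond} is a triple $(E,\cR^+,\psi)$, where $E$ is a finite-dimensional representation of $K$, $\cR^+\subset\cB(E)$ is a unital $K$-algebra and $\psi\in E$ is an invariant unit vector. We write $\cR^-$ for the graded commutant, so that $\cB(E)=\cR^-\hox\cR^+$. The bond is \emph{minimal} if $\psi$ is cyclic and separating for $\cR^\pm$.
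\end{defn}

Cutting a bond by the support projections of $\psi$ in $\cR^\pm$ gives a minimal bond, its \emph{reduction}. Tensor products of bonds are bonds, and the roles of $\cR^+$ and $\cR^-$ may be exchanged. Uniqueness of the GNS representation gives the following.

\begin{lem}\label{lem:gns}
For two minimal bonds, an isomorphism $\cR^+\to\cR'^+$ which matches the vector states is implemented by an equivariant unitary $E\to E'$ sending $\psi$ to $\psi'$. This unitary carries $\cR^-$ onto $\cR'^-$.
\end{lem}

\subsection{Gapped ground states}\label{sec:gs}

Let $\Phi\in\cG$ have ground state $\omega$, which is pure and invariant. We regard $\cA$ as acting on its GNS space $\cH$, where $K$ has a representation fixing the cyclic vector $\Omega$. Put $\cM_x^-=\cA_{(-\infty,x)}''$ and $\cM_x^+=\cA_{[x,\infty)}''$. By Matsui's split property \cite{M20} and \cite[Lemma 2.16]{BO}, $\cM^+_x$ is a $K$-algebra. By Lemma \ref{lem:schmidt} its graded commutant is $\cM_x^-$. One defines
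\[
\ind\Phi=\Ind\cM_0^+ .
\]
For $x<y$, the Fock vacuum projection of $\cA_{[x,y)}$ exhibits $\cM_y^+$ as a corner of $\cM_x^+=\cA_{[x,y)}\hox\cM^+_y$. Hence $\Ind\cM_x^+=\ind\Phi$ for all $x$.

We use two further properties of $\omega$. The first is the area law of Hastings \cite{H07}. It was established for infinite spin chains in \cite{M13}, and for infinite spin and fermion chains in \cite[Section 4]{Uk}.

\begin{thm}[Area law]\label{thm:area}
There is an $S<\infty$ such that the von Neumann entropy of $\omega|_{\cA_X}$ is at most $S$ for every finite interval $X$.
\end{thm}

The second is a weak form of the clustering theorem \cite{HK,NS}. A proof is included in Appendix \ref{app}.

\begin{lem}\label{lem:cluster}
There is a function $\delta(r)\to0$, depending only on bounds for the range, the norms $\|\Phi(X)\|$ and the gap, such that
\[
|\omega(ab)-\omega(a)\omega(b)|\le\delta(r)\|a\|\|b\|,\qquad a\in\cM_x^-,\quad b\in\cM_{x+r}^+,\quad x\in\Z .
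\]
\end{lem}

Let $\rho_x^\pm$ and $e_x^\pm=e_x^\pm(\mu)$ be given by Lemma \ref{lem:schmidt} for $\cM_x^\pm$ and $\Omega$.

\begin{lem}\label{lem:tight}
$\sup_x\omega(1-e_x^+(\mu))\to0$ as $\mu\to0$.
\end{lem}
\begin{proof}
Fix $x$ and $k>1$. Let $z_y$ be the spectral projection of the density matrix of $\omega|_{\cA_{[x,y)}}$ for eigenvalues $\ge1/k$. It is even, has rank at most $k$, and satisfies $\omega(1-z_y)\le S/\log k$. Let $z$ be a weak accumulation point as $y\to\infty$. In the notation of \eqref{eq:nf0} and \eqref{eq:nf1} we have $z\in\cB(\cK^+)$, $0\le z\le1$ and $\omega(z)\ge1-S/\log k$.

We claim that $\Tr_{\cK^+}z\le k$. Let $\Xi\in\cH$ be a unit vector, and let $v_1,\dots,v_m\in\cA_{[x,y)}$ satisfy $\sum v_iv_i^*\le1$. The density matrix of $\Xi$ on $\cA_{[x,y)}$ is at most $1$, so $\sum_i\langle v_i\Xi,z_yv_i\Xi\rangle\le k$. Let $y\to\infty$ and apply Kaplansky's density theorem to the row $(v_1,\dots,v_m)$. This gives $\sum_i\langle v_i\Xi,zv_i\Xi\rangle\le k$ for all $v_i\in\cM_x^+$ with $\sum v_iv_i^*\le1$. Now take for $\Xi$ a product vector with factor $\chi\in\cK^+$, and $v_i=|\xi_i\rangle\langle\chi|$ with $\xi_i$ orthonormal. The claim follows.

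Therefore $\omega(z)=\Tr(\rho_x^+z)\le\omega(e_x^+)+\mu k$, and $\omega(1-e_x^+)\le S/\log k+\mu k$. Take $k=\mu^{-1/2}$.
\end{proof}

\section{Valence bond interactions}\label{sec:vb}

Given a length $L$, put $B_j=[jL,(j+1)L)$. For $Y\subset\Z$, let $\cA[Y]$ be the algebra of $\bigcup_{j\in Y}B_j$. The following is a graded form of the isometric MPS of \cite{SPC}, without translation invariance.

\begin{defn}
A \emph{valence bond model} of length $L$ consists of bonds $(E_j,\cR_j^+,\psi_j)$, $j\in\Z$, and isomorphisms
\[
\iota_j:\cR_j^+\hox\cR_{j+1}^-\longrightarrow q_j\cA_{B_j}q_j
\]
onto corners of the block algebras.
\end{defn}

With $q=q_a\cdots q_b$, the maps $\iota_j$ combine to an identification
\begin{equation}\label{eq:corner}
q\,\cA[a,b]\,q=\cR_a^+\hox\cB(E_{a+1})\hox\cdots\hox\cB(E_b)\hox\cR_{b+1}^- .
\end{equation}
Let $p_j\in\cA[j-1,j]$ correspond to $1\hox|\psi_j\rangle\langle\psi_j|\hox1$, and put $n_j=1-p_j$. The \emph{valence bond interaction} $N$ has the terms $n_j$.

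The $p_j$ are invariant projections and commute with all $q_i$. By \eqref{eq:corner} they commute with each other. For finite $Y$ put $P_Y=\prod_{j\in Y\cup(Y+1)}p_j\neq0$. If $A\in\cA[Y]$, its compression by $\prod_{j\in Y}q_j$ involves only the bonds $j\in Y\cup(Y+1)$, and on these $P_Y$ has rank one. Hence
\begin{equation}\label{eq:ltqo}
P_YAP_Y=\nu(A)P_Y,\qquad A\in\cA[Y],
\end{equation}
for a state $\nu$ on $\cA$. It is the only state which vanishes on all $n_j$, so it is pure and invariant. In its GNS representation the $P_Y$ decrease to the projection onto the cyclic vector. Thus $\nu$ is a ground state of $N$ with gap $1$. We show in Section \ref{sec:line} that there is no other ground state, so that $N\in\cG$.

\begin{prop}\label{prop:approx}
Let $\Phi\in\cG$ have ground state $\omega$, and let $0<\varepsilon\le1$. There are $D$ and $L_0$ such that, for every $L\ge L_0$, there is a valence bond model of length $L$ with minimal bonds and
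\[
\dim E_j\le D,\qquad\Ind\cR_j^+=\ind\Phi,\qquad\omega(n_j)\le\varepsilon\qquad(j\in\Z).
\]
\end{prop}

The proof splits each block in two by comparing purifications, an idea familiar from \cite{BH}.

\begin{proof}
By Lemma \ref{lem:tight}, fix $\mu$ with $\omega(1-e_x^+)\le\varepsilon/16$ for all $x$. At the cut $x$ we have a minimal bond with
\[
E_x=e_x^-e_x^+\cH,\qquad\cR_x^\pm=e_x^\pm\cM_x^\pm e_x^\pm,\qquad\psi_x=e_x^+\Omega/\|e_x^+\Omega\| .
\]
Its dimension is at most $D=2\mu^{-2}$, and $\Ind\cR_x^+=\ind\Phi$ by Lemma \ref{lem:link}. We use the bonds at $x\in L\Z$ and label them by $x$ in this proof. The symbol $o(1)$ denotes a quantity whose norm tends to $0$ as $L\to\infty$, uniformly in the position and in the contractions involved, with $\mu$ fixed.

\emph{The maps $\iota$.} Let $y=x+L$, $B=[x,y)$ and $e=e_x^-e_y^+\ne0$. The graded commutant of $\cA_B$ is $\cN=\cM_x^-\vee\cM_y^+$, and $\cC:=e\cN e$ is isomorphic to $\cR_x^-\hox\cR_y^+$. Let $s$ and $s_0$ be the densities, with respect to $\tr$, of the functionals $\omega|_\cC$ and $a\hox b\mapsto\omega(a)\omega(b)$. Both are invariant, and $s_0\ge\mu^2e$. The dimension of $\cC$ is bounded, so Lemma \ref{lem:cluster} gives $s-s_0=o(1)$. For large $L$ we may therefore define the invariant vector
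\[
\xi=s_0^{1/2}s^{-1/2}\Omega=e\Omega+o(1).
\]
It satisfies $\langle\xi,c\xi\rangle=\tr(s_0c)$ for $c\in\cC$. In particular its support in $\cN$ is $e$. Let $q$ be its support in $\cA_B$.

By Lemma \ref{lem:schmidt}, $(eq\cH,\cC,\xi/\|\xi\|)$ is a minimal bond with graded commutant $q\cA_Bq$. The triple $(E_x\otimes E_y,\cC,\psi_x\otimes\psi_y)$ is also a minimal bond, with graded commutant $\cR_x^+\hox\cR_y^-$. The two vector states agree on $\cC$. Lemma \ref{lem:gns} thus gives an isomorphism $\iota:\cR_x^+\hox\cR_y^-\to q\cA_Bq$, which we assign to $B$.

For $a\in\cR_x^+$ there is an $a^\sharp\in\cR_x^-$ with $a^\sharp\Omega=a\Omega$. Its norm is at most a constant times $\|a\|$, because $\omega\ge\mu\tr$ on $\cR_x^-$. The unitary of Lemma \ref{lem:gns} intertwines $\cC$, so $\iota(a\hox1)\xi=a^\sharp\xi$. Since $a^\sharp e\Omega=e_y^+a^\sharp\Omega=e_y^+a\Omega$, we obtain the first of the relations
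\begin{equation}\label{eq:mirror}
\iota(a\hox1)\,e_x^-e_y^+\Omega=e_y^+a\Omega+o(1),\qquad
\iota(1\hox b)\,e_x^-e_y^+\Omega=e_x^-b\Omega+o(1).
\end{equation}
The second holds for $b\in\cR_y^-$ by the same argument.

\emph{The energy.} Let $w<x<y$ be consecutive cuts, and let $\iota'$ and $\iota$ be the maps for $[w,x)$ and $[x,y)$. Put $\zeta=e_w^-e_x^-e_y^+\Omega$, so that $\|\zeta-\Omega\|\le\frac34\sqrt\varepsilon$. Take homogeneous contractions $b\in\cR_x^-$ and $a\in\cR_x^+$. Using \eqref{eq:mirror} twice, together with $a=ae_x^+$, we find
\begin{align*}
\iota'(1\hox b)\,\iota(a\hox1)\,\zeta
&=\iota'(1\hox b)\,e_w^-e_y^+a\Omega+o(1)\\
&=(-1)^{\partial a\partial b}e_y^+a\,\iota'(1\hox b)\,e_w^-e_x^+\Omega+o(1)
=e_w^-e_y^+\,ba\,\Omega+o(1).
\end{align*}
Expand $|\psi_x\rangle\langle\psi_x|\in\cR_x^-\hox\cR_x^+$ as a sum of boundedly many products $ba$ with bounded coefficients. This operator maps $\Omega$ to $e_x^-\Omega$. Hence $p_x\zeta=\zeta+o(1)$, and $\|n_x\Omega\|\le\frac34\sqrt\varepsilon+o(1)$.
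\end{proof}

\section{The stability of the index}\label{sec:stab}

In this section we remove the differentiability assumptions from \cite[Theorem 3.3]{BO}.

\begin{thm}\label{thm:stab}
The index is constant along every gapped path.
\end{thm}

The reason is that the index can be read off from a finite interval. For related results see \cite[Appendix B]{KSY} and \cite{T}.

\begin{lem}\label{lem:local}
Put $c_0=10^{-4}$. Let $\Phi\in\cG$ have ground state $\omega$, and consider a valence bond model of length $L$. Suppose that $\omega(n_j)\le c_0$ for $j=-1,0,1$. Suppose also that $|\omega(ab)-\omega(a)\omega(b)|\le c_0$ for all contractions $a\in\cM_{-L}^-$ and $b\in\cM_L^+$. Then $\ind\Phi=\Ind\cR_0^+$.
\end{lem}
\begin{proof}
Put $P=p_{-1}p_0p_1$. Using $\iota_{-2}$ and $\iota_1$, define the $K$-algebras
\[
\cC^-=\cM_{-2L}^-\hox\cR_{-2}^+\subset\cM_{-L}^-,\qquad\cC^+=\cR_2^-\hox\cM_{2L}^+\subset\cM_L^+ .
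\]
They commute with $P$ and graded-commute with each other. By \eqref{eq:corner} they generate $\cB(P\cH)$, so Lemma \ref{lem:schmidt} applies to them on $P\cH$. The vector $\xi=P\Omega/\|P\Omega\|$ is invariant, and $\|\xi-\Omega\|^2\le6c_0$. For contractions $a\in\cC^-$ and $b\in\cC^+$ it follows that
\begin{equation}\label{eq:cov}
|\langle\xi,ab\,\xi\rangle-\langle\xi,a\xi\rangle\langle\xi,b\xi\rangle|\le c_0+6\sqrt{6c_0}<\tfrac15 .
\end{equation}

In the case \eqref{eq:nf1}, the choice $a=\sigma_y$, $b=\sigma_x$ violates \eqref{eq:cov}. So $\cC^+$ is a factor. Choose homogeneous Schmidt vectors for $\xi$. If all Schmidt weights were at most $1/2$, some set of them would have total weight $t\in[1/3,2/3]$. The corresponding projections in $\cC^\pm$ would give $t-t^2\ge2/9$ in \eqref{eq:cov}. Hence the largest weight exceeds $1/2$ and is simple. Its spectral projection $e\in\cC^+$ is invariant, and $e\cC^+e=\C e$.

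Finally, $q_0q_1\cM_0^+q_0q_1=\cR_0^+\hox\cB(E_1)\hox\cC^+$. The corner of $\cM_0^+$ given by $p_1e$ is therefore isomorphic to $\cR_0^+$, and Lemma \ref{lem:link} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
A weak-$*$ accumulation point of $\omega_s$ as $s\to s_0$ is a ground state of $\Phi(s_0)$. By uniqueness, $s\mapsto\omega_s$ is weak-$*$ continuous. The function $\delta$ of Lemma \ref{lem:cluster} can be chosen independent of $s$. Apply Proposition \ref{prop:approx} to $\Phi(s_0)$ with $\varepsilon=c_0/2$, taking $L$ so large that $\delta(2L)\le c_0$. For $s$ near $s_0$ the resulting model satisfies the hypotheses of Lemma \ref{lem:local} for $\omega_s$. So the index is locally constant.
\end{proof}

\section{Deformation to a valence bond interaction}\label{sec:line}

\begin{thm}\label{thm:line}
Let $\Phi\in\cG$ have range $R$ and ground state $\omega$. There is an $\varepsilon>0$ with the following property. If $N$ is a valence bond interaction of any length $L\geq R$ and $\omega(n_j)\le\varepsilon$ for all $j$, then $(1-t)\Phi+tN$, $t\in[0,1]$, is a smooth gapped path.
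\end{thm}

The difficulty lies at small $t$, because we have no stability theorem for the gap of $\Phi$ itself. We write $N=\tilde N-\sum v_j$, where the terms of $\tilde N$ annihilate the ground state of $\Phi$ exactly and the $v_j$ are small. Adding $t\tilde N$ protects the gap against perturbations of size proportional to $t$. This is just enough to absorb $t\sum v_j$.

\subsection{Locality}

We treat the blocks $B_j$ as sites. Unless stated otherwise, constants in this section do not depend on $L$. Let $\bE_{j,r}$ be the trace-preserving conditional expectation onto $\cA[j-r,j+r]$. Put $d_{j,r}(A)=\|A-\bE_{j,r}A\|$ and
\[
\|A\|_{k,j}=\|A\|+\sup_{r\ge0}(1+r)^kd_{j,r}(A),\qquad
\|A\|_{*,j}=\|A\|+\sup_{r\ge0}e^{\sqrt r}d_{j,r}(A).
\]
An even local element commutes with every element of disjoint support. So for even $F$,
\begin{equation}\label{eq:comm}
\|[F,A]\|\le C(1+|i-j|)^{-3}\|F\|_{3,j}\|A\|_{3,i}.
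\end{equation}
Let $\fH_M$ be the set of formal sums $H=\sum_j(h_j^0+h_j)$ of even self-adjoint terms with
\[
h_j^0\in\cA_{B_j},\qquad\sup_j\|h_j^0\|<\infty,\qquad\|h_j\|_{*,j}\le M .
\]
No particular bound is placed on the $h_j^0$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:LR}
For each $M$ there are constants $C$ and $v$ such that the following hold.
\begin{enumerate}
\item[(i)] Each $H\in\fH_M$ generates a dynamics $\tau_u$, whose generator $i[H,\cdot\,]$ has $\Aloc$ as a core, and
\[
d_{j,2r+1}(\tau_u(A))\le2d_{j,r}(A)+C\|A\|e^{v|u|-\sqrt r/4}.
\]
If $h_j\in\cA[j-1,j]$ for all $j$, then $\sqrt r/4$ may be replaced by $r$.
\item[(ii)] Let $F_j(\lambda)$ be even, self-adjoint and continuous in $\lambda\in[0,1]$, with $\|F_j(\lambda)\|_{7,j}\le M$. Then the equation $\frac d{d\lambda}\beta_\lambda(A)=-i\beta_\lambda\big(\sum_j[F_j(\lambda),A]\big)$ with $\beta_0=\mathrm{id}$ defines automorphisms commuting with $\Theta$, and $\|\beta_\lambda^{\pm1}(A)\|_{3,j}\le C\|A\|_{3,j}$.
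\item[(iii)] If each $h_j$, respectively each $F_j(\lambda)$, converges in norm while $M$ and the $h_j^0$ stay fixed, then $\tau_u(A)$, respectively $\beta_\lambda(A)$, converges in norm for every $A$.
\end{enumerate}
\end{lem}

For $\gamma>0$, fix a real even function $f$ with $\int f=1$ and $|f(u)|\le Ce^{-c|u|^{3/4}}$ whose Fourier transform is supported in $[-\gamma/4,\gamma/4]$. The Fourier transform of a Gevrey bump function will do. Following \cite{HW,BMNS}, define
\[
T(A)=\int f(u)\tau_u(A)\,du,\qquad I(A)=\int f(u)\int_0^u\tau_{u'}(A)\,du'\,du .
\]
Then $i[H,I(A)]=T(A)-A$. If $\Omega$ is a non-degenerate ground state vector with gap larger than $\gamma/4$, then $T(A)\Omega=\langle\Omega,A\Omega\rangle\Omega$. Splitting the integrals at $|u|=\sqrt r/8v$ gives
\begin{equation}\label{eq:filter}
\|T(A)\|_{7,j}+\|I(A)\|_{7,j}\le C(M,\gamma)\|A\|_{*,j}.
\end{equation}
If $h_j\in\cA[j-1,j]$ for all $j$, we split at $|u|=r/2v$ instead and obtain
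\begin{equation}\label{eq:filter2}
\int|f(u)|\,d_{j,2r+1}(\tau_u(A))\,du\le C\|A\|e^{-cr^{3/4}},\qquad A\in\cA[j-r,j+r].
\end{equation}

\subsection{Stiff ground states}

For a state $\phi$ and $A\in\Aloc$ put $\cE(A)=\phi(A^*[H,A])$. We say that $\phi$ is a ground state with gap $\gamma$ if $\cE(A)\ge\gamma\big(\phi(A^*A)-|\phi(A)|^2\big)$ for all such $A$. Since $\Aloc$ is a core, this means that the GNS Hamiltonian has a one-dimensional kernel and no spectrum in $(0,\gamma)$.

\begin{defn}
A ground state $\phi$ of $H$ has \emph{stiffness} $\sigma$ if
\[
\cE(A)\ge\sigma\sum_{j\in\Lambda}\phi(A^*w_jA),\qquad A\in\Aloc,
\]
for every finite $\Lambda$ and all self-adjoint $w_j$ with $\phi(w_j^2)=0$ and $\|w_j\|_{3,j}\le1$.
\end{defn}

For a fixed state $\phi$, both the gap and the stiffness add when Hamiltonians are added. Every ground state has stiffness $0$.

\begin{lem}\label{lem:stiff}
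The ground state $\nu$ of a valence bond interaction has stiffness $1/80$.
\end{lem}
\begin{proof}
We work in the GNS representation of $\nu$. Fix $j$ and write $w=w_j$. Put $P_r=P_{[j-r,j+r]}$ for $r\geq0$, $P_{-1}=1$ and $Q_r=P_{r-1}-P_r$. By \eqref{eq:ltqo} and $w\Omega=0$,
\[
\|(\bE_{j,r}w)P_r\|=\|(\bE_{j,r}w)\Omega\|\le(1+r)^{-3}.
\]
Hence $\|wP_r\|\le2(1+r)^{-3}$ and $\|wQ_r\|\le16(1+r)^{-3}$. Since $\sum_rQ_r=1-|\Omega\rangle\langle\Omega|$, every vector $\xi$ satisfies
\[
\langle\xi,w\xi\rangle\le16\sum_{r,s\ge0}\frac{\|Q_r\xi\|\,\|Q_s\xi\|}{(1+\max(r,s))^3}\le24\sum_{r\ge0}\frac{\|Q_r\xi\|^2}{(1+r)^2}.
\]
Now use $Q_r\le n_{j-r}+n_{j+r+1}$ and sum over $j$. This gives $\sum_j\langle\xi,w_j\xi\rangle\le80\sum_k\langle\xi,n_k\xi\rangle$. For $\xi=A\Omega$ the last sum is $\cE(A)$.
\end{proof}

\begin{lem}\label{lem:unique}
Let $\nu$ be the state of a valence bond model. Let $\beta$ be an automorphism commuting with $\Theta$ such that $\sup_j\|\beta^{-1}(n_j)\|_{3,j}<\infty$. Suppose that $\phi=\nu\circ\beta$ is a gapped ground state of $H\in\fH_M$ with positive stiffness. Then $H$ has no other ground state. In particular, every valence bond interaction belongs to $\cG$.
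\end{lem}
\begin{proof}
Let $\varphi$ be a ground state. Since $\phi$ is pure, it suffices to treat $(\varphi+\varphi\circ\Theta)/2$. So we assume that $\varphi$ is even.

\emph{An energy bound.} Expand $H$ as an interaction by telescoping each $h_j$ with the $\bE_{j,r}$. The terms crossing any given cut have total norm at most $C$. Let $X$ be a finite interval of blocks and $H_X$ the sum of the terms inside $X$. For a state $\chi$, choose $A_a\in\cA[X]$ with $\sum_aA_a^*AA_a=\chi(A)1$ for all $A\in\cA[X]$. For any state $\chi'$,
\[
\sum_a\chi'(A_a^*[H,A_a])=\chi(H_X)-\chi'(H_X)+O(1),
\]
uniformly in $X$. Taking $(\chi,\chi')=(\phi,\varphi)$ shows that $\varphi(H_X)-\phi(H_X)\le C'$. Now take $(\chi,\chi')=(\varphi,\phi)$ and use the stiffness. The state $\varphi_X=\sum_a\phi(A_a^*\,\cdot\,A_a)$ then satisfies $\sum_j\varphi_X(\beta^{-1}(n_j))\le C''$. As $\varphi_X=\varphi$ on $\cA[X]$, letting $X\uparrow\Z$ shows that the even state $\chi=\varphi\circ\beta^{-1}$ satisfies $\sum_j\chi(n_j)<\infty$.

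\emph{Normality.} In the GNS representation of $\chi$, the vectors $\xi_m=\prod_{|j|>m}p_j\,\Omega_\chi$ converge to $\Omega_\chi$. Let $\chi_m$ be the vector functional of $\xi_m$, and put $X=[-m-1,m]$. By \eqref{eq:ltqo}, $\chi_m=\|\xi_m\|^2\nu$ on $\cA[X^c]$. Both functionals are even. So they also agree on the relative commutant of the matrix algebra $\cA[X]$, whose even part is that of $\cA[X^c]$.

Let $\bE'$ be the average of $\Ad W$ over a finite irreducible group of unitaries $W\in\cA[X]$. It maps $\cA$ onto this commutant. Hence $\chi_m\le C_m\,\chi_m\circ\bE'\le C_m\,\nu\circ\bE'$, and $\chi_m$ is normal in the representation of $\nu$. So is the norm limit $\chi$.

Thus $\varphi$ is a mixture of vector states in the irreducible GNS representation of $\phi$. Ground states form a face \cite[Theorem 5.3.37]{BR}, so each of these vector states is a ground state. Its GNS Hamiltonian differs from that of $\phi$ by a constant. The constant is zero because both spectra have infimum $0$. The vector therefore lies in the kernel of the Hamiltonian of $\phi$, and $\varphi=\phi$.
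\end{proof}

The next proposition adapts the gap stability argument of \cite{BHM,MZ,NSY2}. What matters here is that the admissible perturbation is linear in the stiffness.

\begin{prop}\label{prop:pert}
For $M,\gamma>0$ there is a $c_1=c_1(M,\gamma)\in(0,1)$ such that the following holds. Let $\phi$ be a ground state of $H\in\fH_M$ with gap $\gamma$ and stiffness $\sigma\in(0,1]$. Let $V=\sum_jV_j$, where the $V_j$ are even and self-adjoint with $\|V_j\|_{*,j}\le c_1\sigma$. Let $I_\lambda$ be formed with the dynamics of $H+\lambda V$, and let $\beta_\lambda$ be the flow of $F_j(\lambda)=I_\lambda(V_j)$. Then, for $\lambda\in[0,1]$, the state $\phi\circ\beta_\lambda$ is a ground state of $H+\lambda V$ with gap $\gamma/2$ and stiffness $c_1\sigma$.
\end{prop}
\begin{proof}
We work in the GNS representation of $\phi$, and write $H$ also for the GNS Hamiltonian. Constants $C$ depend only on $M$ and $\gamma$.

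Suppose first that only finitely many $V_j$ are non-zero. Put $H_\lambda=H+\lambda V$ and $F_\lambda=I_\lambda(V)$. Solve $\dot W_\lambda=iF_\lambda W_\lambda$ with $W_0=1$, so that $\beta_\lambda=\Ad W_\lambda^*$. The map $\lambda\mapsto F_\lambda$ is continuous in the graph norm of $[H,\cdot\,]$, so $W_\lambda$ preserves the domain of $H$. From $i[H_\lambda,F_\lambda]=T_\lambda(V)-V$ we get
\begin{equation}\label{eq:rot}
\tilde H_\lambda:=W_\lambda^*H_\lambda W_\lambda=H+\int_0^\lambda\sum_j\beta_s(T_s(V_j))\,ds .
\end{equation}

Suppose that, for all $s\le\lambda$, the bottom of the spectrum of $H_s$ is a simple eigenvalue with a gap larger than $\gamma/4$. Then each $T_s(V_j)$ commutes with the ground state projection of $H_s$. So $\frac d{ds}\tilde H_s$ commutes with the ground state projection of $\tilde H_s$. By first order perturbation theory this projection is constant, hence equal to $|\Omega\rangle\langle\Omega|$. The elements
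\[
w_j(s)=\beta_s(T_s(V_j))-\phi\big(\beta_s(T_s(V_j))\big)
\]
therefore annihilate $\Omega$. By \eqref{eq:filter} and Lemma \ref{lem:LR}, $\|w_j(s)\|_{3,j}\le Cc_1\sigma$. Choose $c_1$ with $Cc_1\le1/2$. The stiffness and \eqref{eq:rot} then give
\begin{equation}\label{eq:half}
\tilde H_\lambda-E_\lambda\ge\tfrac12H,\qquad(\tilde H_\lambda-E_\lambda)\Omega=0,
\end{equation}
for a scalar $E_\lambda$. Thus the gap of $H_\lambda$ is in fact at least $\gamma/2$. Since $V$ is bounded, a continuity argument extends \eqref{eq:half} to all $\lambda\in[0,1]$.

For general $V$, let $V^\Lambda=\sum_{j\in\Lambda}V_j$ with $\Lambda$ finite, and let $\beta^\Lambda_\lambda$ be its flow. By \eqref{eq:half}, for local $A$ and $\xi=\beta_\lambda^\Lambda(A)\Omega$,
\begin{equation}\label{eq:finite}
\phi\circ\beta^\Lambda_\lambda\big(A^*[H+\lambda V^\Lambda,A]\big)\ge\tfrac12\langle\xi,H\xi\rangle .
\end{equation}
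The right side is at least $\frac\gamma2(\|\xi\|^2-|\langle\Omega,\xi\rangle|^2)$. Next, let $w_j$ be finitely many self-adjoint elements with $\phi\circ\beta_\lambda(w_j^2)=0$ and $\|w_j\|_{3,j}\le1$. Then $\beta_\lambda(w_j)\Omega=0$ and $\|\beta_\lambda(w_j)\|_{3,j}\le C$. So the right side of \eqref{eq:finite} is also at least $\frac\sigma{2C}\sum_j\langle\xi,\beta_\lambda(w_j)\xi\rangle$.

By Lemma \ref{lem:LR}(iii), applied first to the dynamics and then to the flows, $\beta_\lambda^\Lambda\to\beta_\lambda$ pointwise as $\Lambda\uparrow\Z$. In the limit the two lower bounds are the asserted gap and stiffness.
\end{proof}

\subsection{The straight line}

Let $\Phi\in\cG$ have range $R\le L$ and gap $\gamma$. Let $h_j^0$ collect the terms of $\Phi$ inside $B_j$, and let $h_j$ collect those which meet both $B_{j-1}$ and $B_j$. Then $\|h_j\|\le J$ with $J$ independent of $L$. So $H=\sum_j(h_j^0+h_j)$ belongs to $\fH_{3J}$.

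The use of a spectral filter to make local terms annihilate a gapped ground state goes back to \cite{H06,Kit}. We need the corrections to be small in norm.

\begin{lem}\label{lem:correct}
For $\eta>0$ there is an $\varepsilon=\varepsilon(\eta,J,\gamma)>0$ such that the following holds. If $N$ is a valence bond interaction of length $L$ and $\omega(n_j)\le\varepsilon$ for all $j$, then there are even elements $\tilde n_j\ge0$ with $\omega(\tilde n_j)=0$ and $\|\tilde n_j-n_j\|_{*,j}\le\eta$.
\end{lem}
\begin{proof}
Let $m\ge3$, $\varepsilon=e^{-2m}$ and $P=P_{[j-m,j+m]}$. Then $\omega(1-P)\le(2m+2)\varepsilon\le1/2$. Using the dynamics of $H$, put
\[
X=T(P)/\omega(P),\qquad\tilde n_j=(1-X)n_j(1-X).
\]
The element $X$ is even and self-adjoint, $\|X\|\le C$, and $X\Omega=\Omega$. Hence $\omega(\tilde n_j)=0$.

Let $A=\bE_{j,m}\tau_{-u}(n_j)$ and $d_u=d_{j,m}(\tau_{-u}(n_j))$. Then $\|A\Omega\|\le\sqrt\varepsilon+d_u$. By \eqref{eq:ltqo},
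\[
\|AP\|=\frac{\|AP\Omega\|}{\|P\Omega\|}\le\sqrt2\Big(\sqrt\varepsilon+d_u+\sqrt{(2m+2)\varepsilon}\Big).
\]
Also $\|n_j\tau_u(P)\|=\|\tau_{-u}(n_j)P\|\le\|AP\|+d_u$. Integrating against $|f|$ and using \eqref{eq:filter2} gives $\|n_jX\|\le Ce^{-cm^{3/4}}$. So $v_j=\tilde n_j-n_j$ satisfies $\|v_j\|\le Ce^{-cm^{3/4}}$.

Applying \eqref{eq:filter2} to $P$ gives $d_{j,r}(v_j)\le Ce^{-cr^{3/4}}$ for $r\ge2m+3$. For smaller $r$ we use $d_{j,r}(v_j)\le2\|v_j\|$. Hence $\|v_j\|_{*,j}\to0$ as $m\to\infty$, at a rate depending only on $J$ and $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Put
\[
M=3J+4,\qquad\gamma_1=\min(\gamma,1/2),\qquad\sigma_1=c_1(3,1)/80,\qquad\eta=c_1(M,\gamma_1)\sigma_1 .
\]
Take $\varepsilon$ from Lemma \ref{lem:correct}. None of these numbers depends on $L$. Write $v_j=\tilde n_j-n_j$ and $\tilde N=\sum_j\tilde n_j$.

\emph{Step 1: $\omega$ is stiff for $\tilde N$.} Apply Proposition \ref{prop:pert} to $N\in\fH_3$, its ground state $\nu$ and $V=\sum v_j$. It gives a ground state $\nu\circ\beta$ of $\tilde N$ with gap $1/2$ and stiffness $\sigma_1$. By Lemma \ref{lem:unique} there is no other ground state. But $\omega$ is a ground state of $\tilde N$, because $\tilde n_j\ge0$ and $\omega(\tilde n_j)=0$. Hence $\omega=\nu\circ\beta$.

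\emph{Step 2: the gap.} Let $0<t\le1$. By Step 1, $\omega$ is a ground state of $(1-t)H+t\tilde N\in\fH_M$ with gap $\gamma_1$ and stiffness $t\sigma_1$. We have
\[
H_t:=(1-t)H+tN=\big((1-t)H+t\tilde N\big)-t\sum_jv_j,\qquad\|tv_j\|_{*,j}\le c_1(M,\gamma_1)\,t\sigma_1 .
\]
By Proposition \ref{prop:pert}, $H_t$ has a ground state $\omega_t=\nu\circ\beta\circ\beta'$ with gap $\gamma_1/2$ and positive stiffness. It is unique by Lemma \ref{lem:unique}. At $t=0$, uniqueness and the gap hold by hypothesis. The terms of $\Phi$ and $N$ are invariant and have finite range. So $(1-t)\Phi+tN$ is a gapped path, and it satisfies Definition \ref{def:path}(a).

\emph{Step 3: differentiability.} Constants may now depend on $L$. Put $V_j=n_j-h_j^0-h_j$. Let $I_t$ be formed with the dynamics of $H_t$ and the function $f$ for the gap $\gamma_1/2$. For $t>0$, apply Proposition \ref{prop:pert} to $H_t$, $\omega_t$ and a small positive or negative multiple of $\sum V_j$. By uniqueness of the ground states, its flow carries $\omega_t$ to the nearby states $\omega_{t'}$. Hence, for local $A$,
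\begin{equation}\label{eq:deriv}
\frac d{dt}\omega_t(A)=-i\sum_j\omega_t\big([I_t(V_j),A]\big),\qquad0<t\le1 .
\end{equation}
By \eqref{eq:filter}, the sum converges uniformly in $t\in[0,1]$. For $A\in\cA_X$ with $X$ an interval, it is at most $C|X|\|A\|$ in modulus. The states $\omega_t$ are weak-$*$ continuous on $[0,1]$, as in the proof of Theorem \ref{thm:stab}. Each $I_t(V_j)$ is norm continuous by Lemma \ref{lem:LR}(iii), with the $h_j^0$ absorbed into the $h_j$. So the right side of \eqref{eq:deriv} is continuous on $[0,1]$, and \eqref{eq:deriv} extends to $t=0$. This proves Definition \ref{def:path}(b).
\end{proof}

\section{The completeness of the index}\label{sec:complete}

\subsection{Paths of valence bond interactions}

\begin{prop}\label{prop:connect}
For each $D$ there is an $L_1$ such that the following holds. Consider two valence bond models of the same length $L\ge L_1$, with minimal bonds of dimension at most $D$. If $\Ind\cR_j^+=\Ind\cR_j'^+$ for all $j$, then their interactions are joined by a smooth gapped path.
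\end{prop}

As in \cite{CGW,SPC}, we interpolate inside a direct sum of bonds. Two preparatory lemmas are needed. The first replaces ancillas by room in a long block. Let $\cF_L$ be the Fock space of a block, with its representation $u$ of $K$, so that $\cA_{B_j}=\cB(\cF_L)$.

\begin{lem}\label{lem:room}
Fix $D$ and let $L$ be large enough. For every representation $Z$ of $K$ and every invariant subspace $\cF'\subset\cF_L$, both of dimension at most $D$, there is an equivariant isometry $Z\to\cF_L\ominus\cF'$.
\end{lem}
\begin{proof}
Let $K_0$ be the subgroup of unitary elements of $K$. The character of $\cF_L$ at $k\in K_0$ is $\det(1+k)^L$, and $|\det(1+k)|<2^d$ for $k\ne1$. So, for large $L$, every irreducible representation of $K_0$ has multiplicity larger than $2D$ in $\cF_L$.

We embed the irreducible summands of $Z$ one at a time. We may thus assume that the representation $z$ on $Z$ is irreducible and that $\dim\cF'\le2D$. There is a non-zero linear $K_0$-intertwiner $t:Z\to\cF_L\ominus\cF'$. If $K\ne K_0$, choose $k\notin K_0$ and put $t'=u_ktz_k^{-1}$. Then $t+t'$ and $i(t-t')$ are $K$-intertwiners, and one of them is non-zero. By irreducibility, a non-zero $K$-intertwiner is a positive multiple of an isometry.
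\end{proof}

\begin{lem}\label{lem:moves}
The following are smooth gapped paths.
\begin{enumerate}
\item[(i)] The straight line between two valence bond interactions with the same length and the same ground state.
\item[(ii)] A family of valence bond interactions of fixed length whose projections $p_j(s)$ are $C^\infty$, with each derivative bounded uniformly in $j$ and $s$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i) the common ground state has gap $1$ and stiffness $1/80$ along the line, so Lemma \ref{lem:unique} applies. In (ii) only Definition \ref{def:path}(b) needs proof. For $A\in\cA[Y]$ we have $\nu_s(A)=\Tr(P_YA)/\Tr P_Y$, and the denominator is constant. Since $\dot P_Y=\dot P_YP_Y+P_Y\dot P_Y$, we get $|\dot\nu_s(A)|\le2\|\dot P_Y\|\|A\|\le C|Y|\|A\|$.
\end{proof}

Suppose that we replace all bonds of a model by their reductions and restrict the $\iota_j$. The new projection at $j$ dominates $p_{j-1}p_jp_{j+1}$. So the state $\nu$ is unchanged, and Lemma \ref{lem:moves}(i) applies.

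\begin{proof}[Proof of Proposition \ref{prop:connect}]
\emph{Step 1: common bonds.} By Lemma \ref{lem:link}, $\cR_j^+$ and $\cR_j'^+$ are orthogonal corners of a $K$-algebra $\cS_j^+$. Let it act by left multiplication on $\hat E_j=L^2(\cS_j^+,\tr)$, with graded commutant $\cS_j^-$. Let $\hat\psi_j,\hat\psi_j'\in\hat E_j$ be the square roots of the densities of the vector states of $\psi_j,\psi_j'$ on the two corners. They are orthogonal invariant unit vectors. By Lemma \ref{lem:gns}, the reductions of $(\hat E_j,\cS_j^+,\hat\psi_j)$ and $(\hat E_j,\cS_j^+,\hat\psi_j')$ are the given bonds. In this way $\cR_j^-$ and $\cR_j'^-$ become corners of $\cS_j^-$.

The $K$-algebra $\cS_j^+\hox\cS_{j+1}^-$ has the domain of $\iota_j$ as a corner, and that domain is a matrix algebra. Hence $\cS_j^+\hox\cS_{j+1}^-=\cB(Z_j)$ for a Hilbert space $Z_j$. The maps $\iota_j$ and $\iota_j'$ are implemented by isometries $W_j:Z_j^0\to\cF_L$ and $W_j':Z_j^1\to\cF_L$, defined on subspaces of $Z_j$.

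\emph{Step 2: matching the charges.} The operators implementing $k\in K$ on $\cB(Z_j)$ are unique up to a phase, and they preserve $Z_j^0$. Exactly one of them, $z_k$, satisfies $W_jz_k=u_kW_j$ on $Z_j^0$. By uniqueness, $z$ is a representation of $K$. In the same way $W_j'$ determines a representation $z'$. Then $z_k'=\chi_j(k)z_k$, where $\chi_j$ belongs to the abelian group of maps $\chi:K\to U(1)$ satisfying
\[
\chi(kl)=\chi(k)\chi(l)^{(-1)^{\pp(k)}} .
\]
Each such $\chi$ defines a one-dimensional representation $\C_\chi$.

We remove the $\chi_j$ by moving charge along the chain, as in \cite[Appendix A]{KSY}. Put $\eta_0=1$ and solve $\eta_j\bar\eta_{j+1}=\chi_j$ recursively in both directions. Let $Y_j=\C_1\oplus\C_{\eta_j}$ and $\bar Y_j=\C_1\oplus\C_{\bar\eta_j}$, each with basis $y_0,y_1$. Make the replacements
\begin{gather*}
\hat E_j\to\hat E_j\otimes\bar Y_j\otimes Y_j,\qquad
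\cS_j^+\to\cS_j^+\hox\cB(Y_j),\qquad\cS_j^-\to\cS_j^-\hox\cB(\bar Y_j),\\
\hat\psi_j\to\hat\psi_j\otimes y_0\otimes y_0,\qquad\hat\psi_j'\to\hat\psi_j'\otimes y_1\otimes y_1 .
\end{gather*}
The new vectors are invariant, and their reductions are unchanged. The space $Z_j$ becomes $Z_j\otimes Y_j\otimes\bar Y_{j+1}$, with the tensor product of $z$ and the given representations. The domain of $W_j$ becomes $Z_j^0\otimes y_0\otimes y_0$, where this representation is $z$. The domain of $W_j'$ becomes $Z_j^1\otimes y_1\otimes y_1$, where it is $\eta_j\bar\eta_{j+1}z=z'$. So we may assume that $W_j$ and $W_j'$ are equivariant for one representation on $Z_j$. The dimension of $Z_j$ is bounded in terms of $D$.

\emph{Step 3: the path.} For large $L$, Lemma \ref{lem:room} gives equivariant isometries $\hat W_j:Z_j\to\cF_L$ whose ranges are orthogonal to those of $W_j$ and $W_j'$. Let $\theta$ run over $[0,\pi/2]$. We perform the following deformations for all $j$ at once.
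\begin{enumerate}
\item Deform $W_j$ through the equivariant isometries $\cos\theta\,W_j+\sin\theta\,\hat W_j|_{Z_j^0}$.
\item The resulting model is the reduction of the model with bonds $(\hat E_j,\cS_j^+,\hat\psi_j)$ and isometries $\hat W_j$. Pass to the latter along a straight line.
\item Deform $\hat\psi_j$ through the invariant unit vectors $\cos\theta\,\hat\psi_j+\sin\theta\,\hat\psi_j'$.
\item Reverse (2) and (1) for the primed model.
\end{enumerate}
In (1) and (3) the projections $p_j$ are trigonometric polynomials in $\theta$, with degrees and coefficients bounded uniformly in $j$. By Lemma \ref{lem:moves}, every stage is a smooth gapped path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(i) is Theorem \ref{thm:stab}. Assume (i). Choose $\varepsilon\le1$ for which Theorem \ref{thm:line} holds for both $\Phi_0$ and $\Phi_1$. Proposition \ref{prop:approx} gives a bound $D$ and, for every large $L$, valence bond interactions $N_0,N_1$ of length $L$. Take $L$ larger than both ranges and than $L_1(D)$. Theorem \ref{thm:line} joins $\Phi_i$ to $N_i$, and Proposition \ref{prop:connect} joins $N_0$ to $N_1$. This proves (ii).

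It remains to determine the range of the index. Let $\cS$ be a finite-dimensional $K$-algebra, and take every bond equal to $(L^2(\cS,\tr),\cS,1)$. The graded flip identifies $\cR^+\hox\cR^-$ with $\cB(L^2(\cS,\tr))$. By Lemma \ref{lem:room} this is isomorphic to a corner of a long block. We obtain a valence bond interaction $N\in\cG$. By \eqref{eq:ltqo}, its state has no correlations between $\cM_{-L}^-$ and $\cM_L^+$. So $\ind N=\Ind\cS$ by Lemma \ref{lem:local}.

Now let $K=G\times\{\pm1\}$, and let $(\kappa,\qq,[\upsilon])$ be given. On $l^2(G)$ define unitary/anti-unitary operators by $V_g\delta_h=\upsilon(g,h)\delta_{gh}$. They form a projective representation with cocycle $\upsilon$. If $\kappa=1$, take $\cS=\cB(l^2(G))\otimes\fC$ with the action described in Section \ref{sec:index}. If $\kappa=0$, take $\cS=\cB(l^2(G)\otimes\C^2)$, graded by $\sigma_z$. Let $g$ act by $\Ad(V_g\otimes C^{\pp(g)}\sigma_x^{\qq(g)})$, where $C$ is complex conjugation. In both cases $\Ind\cS=(\kappa,\qq,[\upsilon])$.
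\end{proof}

\subsection{Non-injective representations and spin chains}\label{sec:var}

\begin{rem}
If $U$ is not injective, Theorem \ref{thm:main} classifies $\cG$ by the index for $U(G)$. The index for $G$ can be strictly coarser. Let the quaternion group $Q_8$ act on $\C^3$ through its quotient $\{\mathrm{diag}(1,\pm1,\pm1)\}\cong\Z_2^2$. There are $2\cdot4\cdot2=16$ phases. Since $H^2(Q_8,U(1))=0$, the index for $Q_8$ takes at most $8$ values.
\end{rem}

One fixed set of ancillas removes this discrepancy. Add $|G|$ modes to each site, carrying the regular representation of $G$, composed with complex conjugation when $\pp(g)=1$. Let $\Phi^{\rm st}$ be $\Phi$ plus the number operators of the new modes.

\begin{cor}
Let $U$ be any representation of $G$. Then $\ind\Phi_0=\ind\Phi_1$ if and only if $\Phi_0^{\rm st}$ and $\Phi_1^{\rm st}$ are joined by a smooth gapped path.
\end{cor}
\begin{proof}
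The new annihilation operators lower the energy, so every ground state of $\Phi^{\rm st}$ is the vacuum on the new modes. Hence $\Phi^{\rm st}$ has a unique gapped ground state. The vacuum projection of the new modes on $[0,\infty)$ exhibits the old half-chain algebra as a corner of the new one. So the index is unchanged. The enlarged representation is injective, and Theorem \ref{thm:main} applies.
\end{proof}

Finally, consider the spin chain $\bigotimes_\Z\mathrm M_d$ with $\alpha_g=\bigotimes\Ad U_g$. Ogata's index is the class in $H^2(G,U(1)_\pp)$ of the action on the type I factor $\cM_0^+$.

\begin{thm}
Suppose that $U$ is a representation such that $U_g$ is not a scalar for any $g\ne e$. Then conditions (i)--(iii) of Theorem \ref{thm:main} are equivalent for the spin chain, and the index is a bijection from the set of phases onto $H^2(G,U(1)_\pp)$.
\end{thm}
\begin{proof}
Repeat the proof with $K=G$ and all gradings trivial, so that $K$-algebras are type I factors. The split property, the area law and the Lieb--Robinson bound hold by \cite{M13,Uk,NSY}. The Fock space entered in two places. In Section \ref{sec:gs}, the class of $\cM_x^+=\cA_{[x,y)}\otimes\cM_y^+$ equals that of $\cM_y^+$, because the action on $\cA_{[x,y)}$ comes from a genuine representation. In Lemma \ref{lem:room}, the character is now $(\Tr U_g)^L$, and $|\Tr U_g|<d$ for $g\ne e$ with $\pp(g)=0$. Every class is realized by $\cS=\cB(l^2(G))$.
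\end{proof}

\appendix
\section{Lieb--Robinson bounds and clustering}\label{app}

We use the following form of the Lieb--Robinson bound; see \cite[Lemmas B.4 and B.5]{BO} and \cite[Theorem 3.1 and Corollary 4.4]{NSY}. Let $F(m)=(1+m)^{-a}e^{-bm^\theta}$ with $a>1$, $b\ge0$ and $0<\theta\le1$. Let $\Psi$ be an even interaction, possibly depending continuously on time, with $\sum_{Z\ni x,y}\|\Psi(Z)\|\le M'F(|x-y|)$ for all $x,y$. Then its infinite volume evolution $\tau$ exists. For an elapsed time $u$, a homogeneous $A$ supported in a finite set $X$, and a set $Y$ disjoint from $X$, put
\[
\Delta=C\|A\|\,(e^{v|u|}-1)\sum_{x\in X,\,y\in Y}F(|x-y|).
\]
The graded commutator of $\tau(A)$ with a homogeneous contraction supported in $Y$ has norm at most $\Delta$. If $Y^c$ is a finite interval, then $\tau(A)$ is also within $\Delta$ of its conditional expectation onto $Y^c$. The constants $C$ and $v$ depend only on $F$ and $M'$, and not on the number of modes per site.

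\begin{proof}[Proof of Lemma \ref{lem:LR}]
Expand the term at $j$ into the differences of its images under $\bE_{j,r}$ and $\bE_{j,r-1}$. This gives an even interaction on the chain of blocks. It satisfies the above hypothesis, with $M'$ a fixed multiple of $M$, for the following functions:
\[
F(m)=(1+m)^{-2}e^{-\sqrt m/2},\qquad F(m)=(1+m)^{-2}e^{-m},\qquad F(m)=(1+m)^{-5}.
\]
These correspond to (i), to its nearest neighbour case, and to (ii). In (i) we remove the terms $h_j^0$ by passing to the interaction picture. Their evolution preserves supports and norms and commutes with every $\bE_{j,r}$, so they do not affect the constants.

Apply the bound to the homogeneous parts of $\bE_{j,r}A$, with $Y=[j-2r-1,j+2r+1]^c$. This gives
\[
d_{j,2r+1}(\tau(A))\le2d_{j,r}(A)+C\|A\|e^{v|u|}\sum_{m>r}mF(m),
\]
from which the estimates in (i) and (ii) follow.

The elements with $\|A\|_{3,0}<\infty$ form a dense subspace which is invariant under the dynamics. By \eqref{eq:comm} and dominated convergence, such an $A$ is the limit of $\bE_{0,r}A$ in the graph norm. Hence $\Aloc$ is a core.

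For (iii), it suffices to treat local $A$. Duhamel's formula bounds the difference of two evolutions of $A$ by a time integral of $\sum_j\|[F_j-F_j',A']\|$, or of the same sum with $h_j-h_j'$. Here $A'$ is an evolution of $A$ under the limiting generator, and $\|A'\|_{3,0}$ is bounded. Apply \eqref{eq:comm} and dominated convergence once more.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cluster}]
By Kaplansky's theorem, and at the cost of a constant factor, we may assume that $a$ and $b$ are local homogeneous contractions of the same degree with $\omega(b)=0$. The function
\[
h(u)=\omega(a\tau_u(b))-(-1)^{\partial b}\omega(\tau_u(b)a)
\]
is the Fourier transform of $m_+-m_-$. Here $m_\pm$ are complex measures on $\pm[\gamma,\infty)$ with finite first moments, each of total mass $\omega(ab)$. For $|\lambda|\ge\gamma$ we have
\[
\frac2{\pi\gamma}\int\frac{\sin(\gamma u/2)\sin(\lambda u)}{u^2}\,du=\operatorname{sgn}\lambda .
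\]
Integrating this against $m_+-m_-$ gives
\[
|\omega(ab)|\le\frac1{\pi\gamma}\int\frac{|\sin(\gamma u/2)|}{u^2}\,|h(u)|\,du .
\]
The Lieb--Robinson bound with $F(m)=(1+m)^{-3}$ gives $|h(u)|\le\min\{2,\,C(e^{v|u|}-1)/r\}$. By dominated convergence, the resulting bound tends to $0$ as $r\to\infty$.
\end{proof}

\end{document}
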